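\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\newenvironment{remark}{\begin{rem} \rm}{\end{rem}}
\newtheorem{ques}[theorem]{Question}
\newenvironment{question}{\begin{ques} \rm}{\end{ques}}

\newcommand{\real}{\mathbb{R}}
\newcommand{\cplx}{\mathbb{C}}
\newcommand{\ball}{\mathbb{B}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\hRm}{\widehat{\mathrm{Rm}}}
\newcommand{\hD}{\hat D}
\newcommand{\hJ}{\hat J}
\newcommand{\st}{\mathrm{st}}
\newcommand{\no}{\noindent}

\title{Contact sphere theorems in higher dimensions.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\no Let $(M,\xi)$ be a closed contact manifold of dimension $2n+1\geq 5$, and $g$ a compatible Riemannian metric. We prove that if the sectional curvature of $g$ is positive and $5/9$-pinched, then the universal cover with one point removed is the standard contact $\real^{2n+1}$. In particular, $\xi$ is universally tight. If the curvature is $99/100$-pinched, the universal cover is the standard contact sphere. The constants do not depend on $n$, and no symmetry or integrability is assumed.
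\end{abstract}
\begin{center}
\small {\bf keywords}: contact structures, compatible metrics, sphere theorem, tightness, nodal sets, dividing sets, Darboux balls.
\end{center}

\section{Introduction.}\label{sec:1}
A \emph{contact form} on a manifold $M$ of dimension $2n+1$ is a 1-form $\alpha$ such that
\[
\alpha\wedge (d\alpha)^n\neq 0
\]
at every point, and $\xi=\ker\alpha$ is the associated \emph{contact structure}. The standard examples are $\real^{2n+1}_\st$, with the form $dz+\sum x_i\,dy_i$, and the unit sphere $S^{2n+1}_\st\subset\cplx^{n+1}$, with its field of complex tangencies. Borman, Eliashberg and Murphy \cite{BEM} defined overtwisted discs in every dimension. A contact structure is \emph{tight} if it contains no such disc, and \emph{universally tight} if its lift to the universal cover is tight. Both standard examples are tight \cite{Niederkruger, BEM}.

The classical sphere theorem recognizes the sphere from its curvature. Etnyre, Komendarczyk and Massot \cite{EKM1} discovered that curvature also recognizes the standard contact structure on $S^3$. If a closed contact 3-manifold has a compatible metric (see Section \ref{sec:2}) of strictly $4/9$-pinched positive curvature, then its universal cover is $S^3_\st$. Ge and Huang \cite{GH} lowered the constant to $1/4$. Both proofs depend on characteristic foliations of 2-spheres and on Eliashberg's classification of tight 3-balls, so they leave open the following problem.
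\begin{itemize}
\item[] Is there a contact sphere theorem in dimensions five and higher? That is, does pinching of a compatible metric force the contact structure to be tight, or even standard?
\end{itemize}
The closest general results are in \cite{EKM2}. There, geodesic balls up to the convexity radius are shown to be PS-tight, and balls of a small radius, depending on the dimension, are shown to be standard. The global results we know of need much stronger hypotheses. Olszak \cite{Olszak} treated constant curvature, and He and Sun \cite{HS} treated positively curved Sasakian manifolds, where the Reeb field is Killing and the CR structure is integrable.

We answer the problem affirmatively in all dimensions $2n+1\geq5$ (theorems in Section \ref{sec:6}). As in Riemannian geometry, the theorem has a topological and a differentiable version. Under $5/9$-pinching, there is a homeomorphism from the universal cover to $S^{2n+1}_\st$ which is a contactomorphism away from one point, and $\xi$ is universally tight. Under $99/100$-pinching there is a global contactomorphism. We do not claim that either constant is optimal, and we do not reach $1/4$.

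One step of our argument resembles an idea of Komendarczyk \cite{Kom}. He views dividing sets as nodal sets of a contact Hamiltonian, and controls them by curvature in order to prove tightness. His Hamiltonian comes from a circle symmetry of a 3-manifold. We have no symmetry, and use instead the derivative of the squared distance along the Reeb field. In Section \ref{sec:3} we show that its nodal set divides all geodesic spheres, up to a radius so large that two of the balls cover $M$. This needs an upper bound on the rotation speed of $\xi$ in terms of curvature, which we derive in Section \ref{sec:2} from a dimension count available for $n\geq2$. Sections \ref{sec:4} and \ref{sec:5} prepare the two versions of the theorem, and Section \ref{sec:7} treats pointwise pinching.

\section{Compatible metrics and their cones.}\label{sec:2}
In this section we bound the first derivatives of a contact form by the curvature of a compatible metric. All manifolds are smooth and connected, $n\geq 2$, and $R$ is the Reeb field of $\alpha$.

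\begin{definition}
A metric $g=\langle\,\cdot\,,\,\cdot\,\rangle$ is \emph{compatible} with $\alpha$, and with $\xi=\ker\alpha$, if
\begin{equation}\label{eq:compatible}
\alpha=\langle R,\,\cdot\,\rangle,\qquad d\alpha(X,Y)=2\lambda\,\langle JX,Y\rangle,\qquad J^2X=-X+\alpha(X)R,
\end{equation}
for a constant $\lambda>0$ and an endomorphism $J$ of $TM$.
\end{definition}

\no This is the notion of \cite{EKM1, EKM2}, where $2\lambda$ is the rotation speed. It includes the contact metrics of \cite{Blair}. Note that $J$ is skew, $JR=0$ and $|R|=1$. The pair $(c\alpha,c^2g)$ is again compatible for every constant $c>0$, so we may normalize the curvature by scaling.

Let $D$ be the Levi-Civita connection, $\Rm(X,Y)=[D_X,D_Y]-D_{[X,Y]}$ its curvature, and $K$ the sectional curvature. We write $\Rm_1$ for the curvature tensor of constant curvature $1$, and $\|\cdot\|$ for operator norms. If $a\leq K\leq b$ at a point, Berger's inequality (c.f. \cite{Karcher}) states that the tensor $Q=\Rm-\frac{a+b}{2}\Rm_1$ satisfies
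\begin{equation}\label{eq:berger}
|\langle Q(X,Y)Z,W\rangle|\leq \tfrac23(b-a)\qquad\text{for all unit vectors } X,Y,Z,W.
\end{equation}
(Polarization bounds $\langle Q(X,Y)Z+Q(X,Z)Y,W\rangle$ by $b-a$ in absolute value. By the Bianchi identity, $3\langle Q(X,Y)Z,W\rangle$ is a difference of two such expressions.)

The cone $(0,\infty)\times M$, with
\[
\hat g=d\rho^2+\lambda^2\rho^2 g,\qquad \hat\omega=\tfrac{\lambda}{2}\,d(\rho^2\alpha)=\hat g(\hJ\,\cdot\,,\,\cdot\,),
\]
is an almost K\"ahler manifold. We identify $M$ isometrically with the slice $\rho=1/\lambda$. Along it, the tangent bundle of the cone is
\[
E=\real e\oplus TM,\qquad e=\partial_\rho,\qquad \hJ e=R,\qquad \hJ|_\xi=J.
\]
The connection $\hD$ of the cone and its curvature satisfy
\begin{equation}\label{eq:cone}
\hD_Xe=\lambda X\quad (X\in TM),\qquad \hRm=\Rm-\lambda^2\Rm_1,\qquad \hD_e\hJ=0.
\end{equation}
Here $\Rm$ and $\Rm_1$ are extended by zero in the direction $e$. The last identity holds because dilations preserve $\hJ$ and $\hD(\rho\,\partial_\rho)$ is the identity. Put
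\[
T(U,X,Y)=\langle(\hD_U\hJ)X,Y\rangle,\qquad SX=D_XR-\lambda JX.
\]
Since $|R|=1$, the tensor $S$ takes values in $\xi$. Differentiating $R=\hJ e$ gives
\begin{equation}\label{eq:S}
\langle SU,Y\rangle=T(U,e,Y)\qquad\text{for } U\in TM,\ Y\in\xi.
\end{equation}

We extend all tensors, including the metric, complex multilinearly. For a complex 2-plane $\Pi\subset E_x$ with an orthonormal basis $X,\hJ X,Y,\hJ Y$, define
\[
Z=\frac{X-i\hJ X}{\sqrt2},\qquad W=\frac{Y-i\hJ Y}{\sqrt2},\qquad k(\Pi)=\langle\hRm(\bar Z,\bar W)W,Z\rangle .
\]
The number $k(\Pi)$ is real and independent of the basis. The next lemma is a case of Gray's identity \cite{Gray}, which was applied to contact metric cones in \cite{PSS}. We include a proof, since the constant matters.

\begin{lemma}[\cite{Gray}]\label{th:gray}
If $Z_0,\dots,Z_n$ is a unitary basis of $E_x^{1,0}$, then
\begin{equation}\label{eq:gray}
k(\Pi)=-\frac14\sum_{j}|T(Z_j,Z,W)|^2 .
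\end{equation}
In particular, $T(U,X,Y)^2\leq-2k(\Pi)$ for every real unit vector $U$.
\end{lemma}
\begin{proof}
The endomorphism $\hD_U\hJ$ is skew and anticommutes with $\hJ$. Hence $T$ is skew in its last two arguments, and vanishes when they have opposite types. The cyclic sum of $T$ is $d\hat\omega=0$. It follows that $T$ vanishes unless all three arguments have the same type.

Extend $Z$, $W$ to local fields of type $(1,0)$ on the cone. For any two such fields,
\[
T(U,Z,W)=2i\,\langle\hD_UZ,W\rangle .
\]
Therefore differentiation in a direction of type $(0,1)$ preserves fields of type $(1,0)$, and $\theta(U)=\langle\hD_UZ,W\rangle$ is a form of type $(1,0)$. The cyclic identity gives
\[
2i\,\langle[Z,W],Z_j\rangle=T(Z,W,Z_j)-T(W,Z,Z_j)=-T(Z_j,Z,W)=-2i\,\theta(Z_j).
\]
So the $(1,0)$ part of $[\bar Z,\bar W]$ is $-\sum_j\overline{\theta(Z_j)}\,Z_j$. The vectors $\hD_{\bar Z}\hD_{\bar W}Z$ and $\hD_{\bar W}\hD_{\bar Z}Z$ have type $(1,0)$, and so pair to zero with $W$. Thus
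\[
-k(\Pi)=\langle\hRm(\bar Z,\bar W)Z,W\rangle=-\theta([\bar Z,\bar W])=\sum_j|\theta(Z_j)|^2,
\]
which is \eqref{eq:gray}. Finally, $T(U,X,Y)$ is the real part of $T(U,Z,W)$, and the $(1,0)$ part of a real unit vector has length $1/\sqrt2$. The last claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proposition}\label{th:bounds}
Suppose that $a\leq K\leq b$ at a point $x$. Then, at $x$,
\begin{itemize}
\item[(i)] $\lambda^2\geq a$ and $\|S\|^2\leq\lambda^2-a$,
\item[(ii)] $\lambda^2\leq b+\frac13(b-a)$,
\item[(iii)] $\|\hD_U\hJ\|^2\leq\frac{10}{3}(b-a)$ for every unit vector $U$.
\end{itemize}
\end{proposition}
\begin{proof}
Every complex 2-plane $\Pi$ meets the complex hyperplane $\xi_x\subset E_x$ nontrivially, so we may choose its basis with $Y\in\xi$. After multiplying $X$ by a unit complex number, we have $X=t\,e_1+\sqrt{1-t^2}\,e$. Here $0\leq t\leq1$, and $e_1\in\xi$ is a unit vector orthogonal to $Y$ and $JY$. The vectors
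\[
e_1,\qquad e_2=\hJ X=t\,Je_1+\sqrt{1-t^2}\,R,\qquad e_3=Y,\qquad e_4=JY
\]
are orthonormal in $T_xM$. Write $K_{ij}=K(e_i,e_j)$. Expanding $k(\Pi)$ with \eqref{eq:cone} and the Bianchi identity, we obtain
\begin{equation}\label{eq:k}
4k(\Pi)=t^2(K_{13}+K_{14})+K_{23}+K_{24}-2(1+t^2)\lambda^2-2t\,\langle\Rm(e_1,e_2)e_4,e_3\rangle .
\end{equation}
Put $\tau=(1+t^2)/2$, so that $t\leq\tau$ and $\frac12\leq\tau\leq1$. By \eqref{eq:berger},
\begin{equation}\label{eq:k-bounds}
\tau\Bigl(a-\lambda^2-\frac{b-a}{3}\Bigr)\leq k(\Pi)\leq\tau\Bigl(b-\lambda^2+\frac{b-a}{3}\Bigr).
\end{equation}

For \emph{(i)}, take $X=e$ and any unit $Y\in\xi$. Then $t=0$, and \eqref{eq:S}, \eqref{eq:k} and Lemma \ref{th:gray} give, for every unit $U\in T_xM$,
\[
\langle SU,Y\rangle^2\leq-2k(\Pi)=\lambda^2-\tfrac12\bigl(K(R,Y)+K(R,JY)\bigr)\leq\lambda^2-a .
\]

For \emph{(ii)}, we find a plane with $k(\Pi)=0$. Choose $Z_0=(e-iR)/\sqrt2$. On vectors $Z,W$ of type $(1,0)$ we have $T(Z_0,Z,W)=\sqrt2\,T(e,Z,W)=0$, by \eqref{eq:cone}. So $k(\Pi)=0$ as soon as
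\[
T(Z_j,Z,W)=0,\qquad j=1,\dots,n.
\]
These are $n$ linear equations in $Z\wedge W$. The Grassmannian of 2-planes in $E^{1,0}_x\cong\cplx^{n+1}$, in its Pl\"ucker embedding, is a complex projective variety of dimension $2(n-1)$. Since $n\geq2$, this dimension is at least $n$, and the variety meets any intersection of $n$ hyperplanes. For the resulting plane, the upper bound in \eqref{eq:k-bounds} yields \emph{(ii)}.

For \emph{(iii)}, the lower bound in \eqref{eq:k-bounds} and \emph{(ii)} show that $-2k(\Pi)\leq\frac{10}{3}(b-a)$ for all $\Pi$. The vector $(\hD_U\hJ)X$ is orthogonal to $X$ and $\hJ X$, so Lemma \ref{th:gray} bounds its length as claimed.
\end{proof}

\begin{remark}
For $a=b$ we get $K=\lambda^2$ and $\hD\hJ=0$, so the cone is K\"ahler. This is the theorem of Olszak \cite{Olszak}, of which Proposition \ref{th:bounds} is a quantitative form.
\end{remark}

\section{Dividing sets of geodesic spheres.}\label{sec:3}
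A vector field is \emph{contact} if its flow preserves $\xi$. Each function $H$ determines a unique contact field $X_H$ with $\alpha(X_H)=H$. By \eqref{eq:compatible}, it is
\begin{equation}\label{eq:XH}
X_H=H\,R+\frac{1}{2\lambda}\,J\nabla H .
\end{equation}
A hypersurface transverse to $X_H$ is \emph{convex} in the sense of Giroux, and its \emph{dividing set} is its intersection with the nodal set $H^{-1}(0)$. We look for one Hamiltonian which makes a whole family of concentric geodesic spheres convex.

Assume that $g$ is complete and $0<\delta\leq K\leq1$. Fix $p\in M$, and let $r=d(p,\cdot)$ and $\nu=\nabla r$. For $r$ smaller than $\pi$ and than the injectivity radius at $p$, the Hessian comparison theorem gives
\begin{equation}\label{eq:hessian}
\cot r\leq\nabla^2r(X,X)\leq\sqrt\delta\cot(\sqrt\delta\, r)\qquad\text{for unit } X\perp\nu .
\end{equation}
Consequently, if $X$, $Y$, $\nu$ are mutually orthogonal, then
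\begin{equation}\label{eq:w}
|\nabla^2r(X,Y)|\leq w(r)\,|X|\,|Y|,\qquad w(r)=\tfrac12\bigl(\sqrt\delta\cot(\sqrt\delta\, r)-\cot r\bigr).
\end{equation}
The function $w$ is nonnegative and nondecreasing on $(0,\pi)$, because $\sin(\sqrt\delta\, r)\geq\sqrt\delta\sin r$ there.

\begin{theorem}\label{th:field}
Let $\ell<\pi$ be at most the injectivity radius at $p$, and suppose that
\begin{equation}\label{eq:condition}
w(\ell)<\lambda-\sqrt{\lambda^2-\delta}\, .
\end{equation}
On the geodesic ball $B(p,\ell)$, let $H$ be the derivative of $r^2/2$ along $R$. Then $X_H$ vanishes at $p$, and there is a constant $c>0$ such that
\[
dr(X_H)\geq c\,r\qquad\text{on } B(p,\ell)\setminus\{p\}.
\]
In particular, all geodesic spheres about $p$ of radius less than $\ell$ are convex, and are divided by the nodal set of $H$.
\end{theorem}
\begin{proof}
The function $H$ is smooth, with $H(p)=0$ and $\nabla H(p)=R$. So $X_H(p)=0$ by \eqref{eq:XH}. Away from $p$ we have $H=rf$, where $f=\langle R,\nu\rangle$. Put $s=\sqrt{1-f^2}$. The vectors $J\nu$, $\nu-fR$ and $R-f\nu$ all have length $s$. Moreover, $J\nu$ and $R-f\nu$ are orthogonal to each other and to $\nu$. Since $S$ takes values in $\xi$ and $\nabla^2r(\,\cdot\,,\nu)=0$,
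\begin{eqnarray*}
df(J\nu)&=&\langle D_{J\nu}R,\nu\rangle+\langle R,D_{J\nu}\nu\rangle\\
&=&-\lambda s^2+\langle SJ\nu,\nu-fR\rangle+\nabla^2r(J\nu,R-f\nu)\\
&\leq&-\bigl(\lambda-\sqrt{\lambda^2-\delta}-w(\ell)\bigr)\,s^2 .
\end{eqnarray*}
The last line uses Proposition \ref{th:bounds}\,\emph{(i)} and \eqref{eq:w}. Write the expression in parentheses as $2\lambda c$. Then $0<c\leq\frac12$, by \eqref{eq:condition}. From \eqref{eq:XH} and $dr(J\nu)=0$ we conclude that
\[
dr(X_H)=Hf-\frac{1}{2\lambda}\,dH(J\nu)=r\Bigl(f^2-\frac{1}{2\lambda}\,df(J\nu)\Bigr)\geq r\,(f^2+c\,s^2)\geq c\,r .\qedhere
\]
\end{proof}

\begin{remark}
Only the differences between the principal curvatures of the spheres enter \eqref{eq:condition}, and their signs play no role. This is why the theorem reaches beyond the Riemannian convexity radius.
\end{remark}

\section{Darboux balls and coverings.}\label{sec:4}
We now turn the vector field of Theorem \ref{th:field} into a chart. Let $\ball\subset\real^{2n+1}_\st$ be the closed unit ball. A \emph{Darboux ball} is the image of $\ball$ under a contact embedding of a neighborhood of $\ball$. The dilations $(x,y,z)\mapsto(e^tx,e^ty,e^{2t}z)$ are contactomorphisms. So, by Darboux's theorem, every point is interior to arbitrarily small Darboux balls.

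We use the contact disc theorem \cite[Theorem 2.6.7]{Geiges} in the following form: any two contact embeddings $\ball\to\real^{2n+1}_\st$ differ by a contactomorphism of $\real^{2n+1}_\st$. (Coorientations can be matched by $(x,y,z)\mapsto(x,-y,-z)$.) The next lemma is a contact version of Brown's theorem \cite{Brown}. The stretching argument in its proof comes from \cite{EG} and \cite[Section 3]{CKS}.

\begin{lemma}\label{th:union}
If every compact subset of a contact manifold $N$ lies in the interior of a Darboux ball in $N$, then $N$ is contactomorphic to $\real^{2n+1}_\st$.
\end{lemma}
\begin{proof}
Exhaust $N$ by Darboux balls $N_i=\varphi_i(\ball)$, with $N_i\subset\operatorname{int}N_{i+1}$. It suffices to construct contact embeddings $\psi_i:N_i\to\real^{2n+1}_\st$, each extending the previous one, such that $\psi_i(N_i)$ contains the Euclidean ball of radius $i$. Start with $\psi_1=\varphi_1^{-1}$.

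Given $\psi_i$, the disc theorem provides a contactomorphism $\Theta$ of $\real^{2n+1}_\st$ with $\Theta\circ\varphi_{i+1}^{-1}=\psi_i$ on $N_i$. Multiply the Hamiltonian of the dilations by a function which vanishes near $\varphi_{i+1}^{-1}(N_i)$ and equals $1$ outside a compact subset of $\operatorname{int}\ball$. The resulting contact flow $\Lambda_t$ is complete and fixes $\varphi_{i+1}^{-1}(N_i)$ pointwise. For $t\geq0$ it agrees with the dilations outside $\ball$. Hence $\Lambda_t(\ball)$ contains any given compact set once $t$ is large, and we may take $\psi_{i+1}=\Theta\circ\Lambda_t\circ\varphi_{i+1}^{-1}$.
\end{proof}

\begin{corollary}\label{th:darboux}
Under the assumptions of Theorem \ref{th:field}, the open ball $B(p,\ell)$ is contactomorphic to $\real^{2n+1}_\st$.
\end{corollary}
\begin{proof}
Let $\ell'<\ell$. Cut off $H$ so that it has compact support in $B(p,\ell)$ and is unchanged near $\bar B(p,\ell')$. By Theorem \ref{th:field}, the backward flow eventually carries $\bar B(p,\ell')$ into the interior of a small Darboux ball about $p$. The preimage of that ball is a Darboux ball in $B(p,\ell)$ whose interior contains $\bar B(p,\ell')$. Now apply Lemma \ref{th:union}.
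\end{proof}

We also need two ingredients of the classical sphere theorem, due to Klingenberg and Berger.

\begin{theorem}[{see \cite[Chapter 13]{doCarmo}}]\label{th:classical}
Let $M$ be closed and simply connected, with $\frac14<\delta\leq K\leq1$. Then its injectivity radius is at least $\pi$. If $d(p,q)$ is the diameter of $M$, then
\[
M=\bar B(p,r_0)\cup\bar B(q,r_0),\qquad r_0=\frac{\pi}{2\sqrt\delta}\, .
\]
\end{theorem}
\no Since $r_0<\pi$, each point of $\partial B(p,r_0)$ is a limit of points outside $\bar B(p,r_0)$. Therefore
\begin{equation}\label{eq:cover}
d(p,x)\geq r_0\quad\text{implies}\quad d(q,x)\leq r_0 .
\end{equation}

\section{An almost parallel frame.}\label{sec:5}
This section is needed only for the second version of the main theorem. Following Ruh \cite{Ruh}, we trivialize the bundle $E$, whose curvature is small, and read off a map to Euclidean space from the section $e$. The additional input is Proposition \ref{th:bounds}\,\emph{(iii)}, which keeps $\hJ$ nearly constant in the trivialization. Let $J_0$ be the complex structure of $\cplx^{n+1}$.

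\begin{proposition}\label{th:map}
Let $M$ be closed and simply connected, with a compatible metric satisfying $\frac{99}{100}\leq K\leq1$. Then there is a smooth map $\Phi:M\to\cplx^{n+1}$ such that the real linear maps
\[
L:E_x\to\cplx^{n+1},\qquad L(te+X)=t\,\Phi(x)+\lambda^{-1}d\Phi(X),
\]
satisfy $\langle J_0LU,L\hJ U\rangle>0$ for every $x\in M$ and every nonzero $U\in E_x$.
\end{proposition}
\begin{proof}
Put $\varepsilon=\frac1{100}$ and $\delta=1-\varepsilon$. Proposition \ref{th:bounds} gives $\delta\leq\lambda^2\leq1+\frac\varepsilon3$, so $|\lambda^2-\frac{1+\delta}{2}|\leq\frac56\varepsilon$. By \eqref{eq:berger}, \eqref{eq:cone} and Proposition \ref{th:bounds}\,\emph{(iii)}, for unit vectors $X,Y\in TM$,
\begin{equation}\label{eq:small}
\|\hRm(X,Y)\|\leq\kappa:=\tfrac32\varepsilon=0.015,\qquad\|\hD_X\hJ\|<0.183 .
\end{equation}
Take $p$, $q$, $r_0$ as in Theorem \ref{th:classical}. Here $1.57<r_0<1.58$ and $\tan(r_0/2)<1.01$.

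\medskip
In the first step we construct two local trivializations. Choose a complex linear isometry $E_p\to\cplx^{n+1}$. Extend it, by parallel transport along radial geodesics, to real linear isometries $u_p(x):E_x\to\cplx^{n+1}$ for $x\in B(p,\pi)$. We claim that
\begin{equation}\label{eq:radial}
\|\hD_Xu_p\|\leq\kappa\tan(r/2)\,|X|,\qquad r=d(p,x).
\end{equation}
We may assume $X\perp\nu$. Let $Y(t)$ be the Jacobi field along the radial geodesic with $Y(0)=0$ and $Y(r)=X$. By \eqref{eq:hessian}, the ratio $|Y(t)|/\sin t$ is nondecreasing. The tensor $\hD_Yu_p$ vanishes at $t=0$, and its covariant derivative in $t$ is $-u_p\circ\hRm(\nu,Y)$. So its norm at $t=r$ is at most $\kappa|X|\int_0^r\frac{\sin t}{\sin r}\,dt$, which proves \eqref{eq:radial}.

Fix $x_0\in\partial B(p,r_0)$. Define $u_q$ on $B(q,\pi)$ by radial parallel transport from $q$, normalized by $u_q(x_0)=u_p(x_0)$. It satisfies the analogue of \eqref{eq:radial}. By \eqref{eq:cover}, we have $\|\hD u_q\|\leq1.01\kappa$ on $\{r\geq r_0\}$.

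\medskip
In the second step we patch $u_p$ and $u_q$ over the shell $A=\{r_0\leq r\leq2.6\}$. By Rauch's comparison theorem, each point of $\partial B(p,r_0)$ is joined to $x_0$ within this sphere by a curve of length at most $\pi/\sqrt\delta<3.16$. Along it, $\|\hD(u_p-u_q)\|\leq2.02\kappa$. Each point of $A$ is reached from the sphere by a radial segment of length less than $1.03$, along which $u_p$ is parallel. Hence
\begin{equation}\label{eq:difference}
\|u_p-u_q\|\leq(3.16\cdot2.02+1.03\cdot1.01)\,\kappa<7.5\,\kappa\qquad\text{on } A.
\end{equation}
The shell has width greater than $1$. So there is a smooth function $\chi:M\to[0,1]$ with $|d\chi|\leq1$, equal to $0$ near $\{r\leq r_0\}$ and to $1$ near $\{r\geq2.6\}$. Set
\[
u=(1-\chi)\,u_p+\chi\,u_q,\qquad\Phi=u(e).
\]
Since $\tan1.3<3.61$, estimates \eqref{eq:radial} and \eqref{eq:difference} give $\|\hD u\|\leq(3.61+7.5)\kappa<0.167$ on $M$. By \eqref{eq:cone},
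\[
d\Phi(X)=\lambda\,u(X)+(\hD_Xu)(e).
\]
As $\lambda>0.99$, it follows that $\|L-u\|<0.17$.

\medskip
In the last step we compare the complex structures. Given $x$, let $v$ be the isometry $u_p(x)$ if $r(x)\leq r_0$, and $u_q(x)$ otherwise. Then $\|u-v\|<7.5\kappa<0.12$ at $x$, and so $\|L-v\|<0.29$. Thus, for $U\neq0$, the vector $LU$ is nonzero and
\begin{equation}\label{eq:angle1}
\angle(LU,vU)\leq\arcsin0.29<0.3 .
\end{equation}
The map $v$ is the parallel transport of $u_p(p)$ along a path of length at most $3r_0$. This path is either the radial geodesic from $p$ to $x$, or the broken geodesic through $p$, $x_0$, $q$, $x$. Transport a unit vector $U\in E_x$ along the same path. Then $vU$ is constant along the path, while $v\hJ U$ moves on the unit sphere with speed less than $0.183$, by \eqref{eq:small}. At $p$ we have $v\hJ U=J_0vU$. Therefore, at $x$,
\begin{equation}\label{eq:angle2}
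\angle(J_0vU,v\hJ U)\leq3r_0\cdot0.183<0.87 .
\end{equation}
Combining \eqref{eq:angle2} with \eqref{eq:angle1} for $U$ and $\hJ U$, we get $\angle(J_0LU,L\hJ U)<1.47<\frac\pi2$.
\end{proof}

\section{The Main Theorem and its proof.}\label{sec:6}
For $0<\delta\leq1$, we call a metric \emph{$\delta$-pinched} if $\delta K_0\leq K\leq K_0$ for some constant $K_0>0$.

\begin{theorem}[Main Theorem, topological version]\label{th:main}
Let $(M,\xi)$ be a closed contact manifold of dimension $2n+1\geq5$ with a $5/9$-pinched compatible metric. Let $(\tilde M,\tilde\xi)$ be its universal cover. Then
\begin{itemize}
\item[\emph{(A)}] the complement of any point of $\tilde M$ is contactomorphic to $\real^{2n+1}_\st$,
\item[\emph{(B)}] there is a homeomorphism $\tilde M\to S^{2n+1}_\st$ which is a smooth contactomorphism away from one point,
\item[\emph{(C)}] $\xi$ is universally tight.
\end{itemize}
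\end{theorem}
\begin{proof}
By Myers' theorem $\tilde M$ is closed. After lifting and rescaling, we may assume that $M=\tilde M$ and $\delta=\frac59\leq K\leq1$. Take $p$, $q$ and $r_0=3\pi/(2\sqrt5)$ as in Theorem \ref{th:classical}.

We first check \eqref{eq:condition} at the radius $r_0$. Proposition \ref{th:bounds} gives $\frac59\leq\lambda^2\leq\frac{31}{27}$. The function $\lambda-\sqrt{\lambda^2-\delta}$ decreases in $\lambda$, so
\[
\lambda-\sqrt{\lambda^2-\delta}\ \geq\ \frac{\sqrt{31}-4}{\sqrt{27}}\ >\ 0.3 .
\]
On the other hand, $\sqrt\delta\,r_0=\frac\pi2$ and $0<r_0-\frac\pi2<0.54$, so
\[
w(r_0)=\tfrac12\tan\bigl(r_0-\tfrac\pi2\bigr)<\tfrac12\tan0.54<0.3 .
\]
Hence \eqref{eq:condition} holds for some $\ell$ with $r_0<\ell<\pi$. Theorem \ref{th:field} and Corollary \ref{th:darboux} then apply to both $B(p,\ell)$ and $B(q,\ell)$. In particular, there is a Darboux ball $N\subset B(p,\ell)$ whose interior contains $\bar B(p,r_0)$. Since $d(p,q)\geq\pi$, it does not contain $q$.

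Cut off the Hamiltonian of Theorem \ref{th:field} centered at $q$, so that it has compact support in $B(q,\ell)$ and is unchanged near $\bar B(q,r_0)$. Its flow $\Psi_t$ consists of contactomorphisms of $M$ fixing $q$. Inside $\bar B(q,r_0)$ the distance to $q$ grows at least exponentially along the flow, and no trajectory enters this ball from outside. So, for every compact set $C\subset M\setminus\{q\}$ and all large $t$,
\[
\Psi_t(C)\subset M\setminus\bar B(q,r_0)\subset\bar B(p,r_0)\subset\operatorname{int}N .
\]
Thus $\Psi_t^{-1}(N)$ is a Darboux ball in $M\setminus\{q\}$ whose interior contains $C$. By Lemma \ref{th:union}, $M\setminus\{q\}$ is contactomorphic to $\real^{2n+1}_\st$. Contactomorphisms act transitively on a connected contact manifold, and (A) follows.

The complement of a point in $S^{2n+1}_\st$ is also contactomorphic to $\real^{2n+1}_\st$ \cite[Proposition 2.1.8]{Geiges}. Passing to one-point compactifications gives (B). An overtwisted disc in $\tilde M$ would miss a point, and so would embed in the tight manifold $\real^{2n+1}_\st$. This proves (C).
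\end{proof}

With stronger pinching the exceptional point disappears. We interpolate linearly between two forms which tame the same almost complex structure, a device used in nonpositive curvature by McDuff \cite{McDuff} and Cristofaro-Gardiner \cite{CG}.

\begin{theorem}[Main Theorem, differentiable version]\label{th:main2}
Let $(M,\xi)$ be a closed contact manifold of dimension $2n+1\geq5$ with a $99/100$-pinched compatible metric. Then its universal cover is contactomorphic to $S^{2n+1}_\st$.
\end{theorem}
\begin{proof}
As before, assume that $M$ is simply connected and $\frac{99}{100}\leq K\leq1$. Take $\Phi$ and $L$ from Proposition \ref{th:map}. For $0\leq t\leq1$, define a skew form on $E$ by
\[
\Omega_t(U,V)=(1-t)\,\langle\hJ U,V\rangle+t\,\langle J_0LU,LV\rangle .
\]
It is nondegenerate, because $\Omega_t(U,\hJ U)>0$ for $U\neq0$. Let $\beta=\langle J_0y,dy\rangle$ on $\cplx^{n+1}$, so that $d\beta=2\langle J_0\,\cdot\,,\,\cdot\,\rangle$, and put
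\[
\alpha_t=(1-t)\,\alpha+t\,\lambda^{-1}\Phi^*\beta .
\]
By \eqref{eq:compatible} and the definition of $L$, for $X,Y\in TM$,
\[
\alpha_t(X)=\Omega_t(e,X),\qquad d\alpha_t(X,Y)=2\lambda\,\Omega_t(X,Y).
\]
Consequently
\[
\alpha_t\wedge(d\alpha_t)^n=\frac{(2\lambda)^n}{n+1}\,\bigl(\iota(e)\,\Omega_t^{n+1}\bigr)\big|_{TM}\neq0,
\]
and every $\alpha_t$ is a contact form. By Gray stability, $\xi$ is isotopic to $\ker\alpha_1$.

The map $L$ is injective, so $\Phi=L(e)$ has no zeros. The map $F=\Phi/|\Phi|:M\to S^{2n+1}$ satisfies $F^*\beta=\lambda|\Phi|^{-2}\alpha_1$. It therefore pulls back the volume form $\beta\wedge(d\beta)^n$ of the sphere to a volume form, and is a local diffeomorphism. Since $M$ is closed and the sphere is simply connected, $F$ is a diffeomorphism. It carries $\ker\alpha_1$ to the standard contact structure.
\end{proof}

\section{Conclusions}\label{sec:7}
We end with two consequences. The first uses the fact that $\lambda$ is a global constant, while Proposition \ref{th:bounds} holds at each point separately.

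\begin{corollary}
Let $g$ be a complete compatible metric on a contact manifold of dimension at least five. Suppose that the smallest and largest sectional curvatures at each point $x$ satisfy $a(x)\geq\frac79\,b(x)>0$. Then the manifold is closed, and \emph{(A)}, \emph{(B)}, \emph{(C)} hold.
\end{corollary}
\begin{proof}
Proposition \ref{th:bounds} gives $a(x)\leq\lambda^2\leq\frac13(4b(x)-a(x))\leq\frac{29}{21}a(x)$. Hence $\frac{21}{29}\lambda^2\leq K\leq\frac97\lambda^2$ everywhere. The manifold is closed by Myers' theorem. The ratio of the two bounds is $\frac{49}{87}>\frac59$, so Theorem \ref{th:main} applies.
\end{proof}

The second concerns the contact covering number of Chekanov, van Koert and Schlenk \cite{CKS}, the least number of open sets contactomorphic to $\real^{2n+1}_\st$ which cover the manifold. They show that every sphere $S^{2n+1}$ carries a contact structure for which this number is at least three. The balls $B(p,\ell)$ and $B(q,\ell)$ in the proof of Theorem \ref{th:main} give the following.

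\begin{corollary}
A closed simply connected contact manifold of dimension at least five, with a $5/9$-pinched compatible metric, has contact covering number two.
\end{corollary}

The hypotheses of both theorems hold for every compatible metric which is $C^2$-close to the round one, including those whose Reeb field is not Killing and whose CR structure is not integrable. Pinching of the Ricci curvature cannot replace the hypothesis of Theorem \ref{th:main2}, since there are Sasaki--Einstein homotopy spheres with nonstandard contact structures (c.f. \cite{BMvK}).

Our constants come from \eqref{eq:condition} and from the estimates of Section \ref{sec:5}, and we know of no example showing that either is necessary. In view of \cite{GH} and of the differentiable sphere theorem \cite{BS}, the following higher dimensional form of \cite[Question 6.4]{EKM1} is natural.

\begin{question}
Does a strictly $1/4$-pinched compatible metric on a closed contact manifold force the universal cover to be $S^{2n+1}_\st$, for every $n$?
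\end{question}

\end{document}
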